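\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,esint}

\newtheorem{df}{Definition}[section]
\newtheorem{prop}[df]{Proposition}
\newtheorem{lem}[df]{Lemma}
\newtheorem{crl}[df]{Corollary}
\newtheorem{expl}[df]{Example}
\newtheorem{thrm}{Theorem}
\newcommand{\prf}{\noindent\textit{Proof}. }
\newcommand{\cqfd}{\hfill$\square$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\re}{\operatorname{Re}}

\title{\textbf{From ALE to ALF Calabi-Yau metrics\\ in every dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct complete Ricci-flat K\"ahler metrics modelled on Taub-NUT deformations of $\C^N/G$, in every K\"ahler class of every projective crepant resolution. The singularities may extend to infinity. Among the finite groups $G$ compatible with the deformation, we determine exactly those for which a decaying potential exists. They include all the symplectic ones, for which the metrics are hyperk\"ahler. The main tool is a Calabi-Yau theorem whose data need not decay at infinity.
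\end{abstract}

\section*{Introduction}

Auvray \cite{auv1} turned the ALE metrics on the minimal resolution of $\C^2/\mathcal{D}_k$, with $\mathcal{D}_k$ a binary dihedral group, into ALF metrics. This paper does the same for quotient singularities of any dimension, isolated or not. We first describe the models.

\paragraph{Basic material.}
We write $dd^c=\frac i2\partial\bar\partial$. Let $V=\C^{2n}\times\C^{n'}$, of dimension $N\geq2$, have coordinates $(z_1,z_1',\dots,z_n,z_n',z'')$. Let a compact torus $T$ of dimension $r$ act effectively on $V$, with weight $\alpha_j$ on $z_j$, weight $-\alpha_j$ on $z_j'$, and trivially on $z''$. Fix any scalar product on its Lie algebra $\ft$, so that $\ft=\ft^*=\R^r$. For $\tau\in\C^r$, set
\[
 e^{\tau}z=\big(e^{\alpha_j\cdot\tau}z_j,\;e^{-\alpha_j\cdot\tau}z_j',\;z''\big),\qquad w(z)=\sum_j z_jz_j'\,\alpha_j\in\C^r .
\]
\begin{df}
The Taub-NUT deformation of mass $m>0$ is $\omega_m=dd^c\varphi_m$, where
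\[
 \varphi_m(z)=\min_{t\in\R^r}\Big(|e^{-t}z|^2+\frac{|t|^2}{m}\Big)+2m|w(z)|^2 .
\]
We let $\omega_0=dd^c|z|^2$. A finite group $G\subset SU(N)$ is compatible if it normalises $T$ and preserves both the scalar product of $\ft$ and the function $|w|$.
\end{df}
The $\omega_m$ are well-known complete Ricci-flat metrics \cite{grg,bd}, and a compatible group preserves them. If $n'=0$, any finite subgroup of $Sp(n)$ normalising $T$ is compatible with any invariant scalar product.
\begin{expl}
Take $N=2$ and $\alpha_1=1$. With $u=e^{-t}|z_1|$ and $v=e^{t}|z_1'|$ at the minimum, $\varphi_m=u^2+v^2+m(u^4+v^4)$. This is LeBrun's potential \cite{leb}, used in \cite{auv1}. The groups $\mathcal{D}_k$ are compatible, although they do not commute with $T$.
\end{expl}

When a finite group $G$ acts on a manifold, $\Sigma$ is the union of the sets $\Fix\gamma$, $\gamma\neq1$. We write $\delta$ for the distance to $\Sigma$, and $\Sigma_L=\{\delta<L\}$. The volume of a set $A$ is $|A|$.

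A metric has \emph{bounded geometry} if it is complete, its injectivity radius is bounded below, and its curvature is bounded with all derivatives. A K\"ahler metric of bounded geometry has uniform holomorphic charts. Its distance functions can be changed by at most $1$ into smooth functions whose derivatives of positive order are bounded. We denote by $C_b^\infty$ the space of functions that are bounded with all their derivatives.

\paragraph{Results.}
The main result is the following.
\begin{thrm}\label{main}
Let $G\neq1$ be compatible, $\pi:Y\to V/G$ a projective crepant resolution, and $\kappa$ a K\"ahler class on $Y$. Consider the condition
\begin{equation}\tag{H}
 \text{for no }\gamma\in G\text{ does }\gamma-1\text{ have rank }2\text{ both on }V\text{ and on }\ft .
\end{equation}
\begin{enumerate}
\item Assume \textup{(H)}. For every $m\geq0$, the class $\kappa$ contains a Ricci-flat K\"ahler form $\omega_{\kappa,m}$ of bounded geometry, with $\omega_{\kappa,m}^N=\pi^*\omega_0^N$, such that on $V\setminus\Sigma$
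\[
 \omega_{\kappa,m}=\omega_m+dd^c\psi_m,\qquad |\nabla^l\psi_m|\leq C_l\,\delta^{-1}\ \text{ on }\{\delta\geq1\},\quad l\geq0 .
\]
Here $\nabla$, $\delta$ and the norms refer to $\omega_m$. If $m>0$, balls of radius $R\geq1$ have volume comparable to $R^{2N-r}$.
\item No other K\"ahler form with this volume form differs from $\omega_{\kappa,m}$ by $dd^c$ of a bounded function.
\item As $m\to0$, $\omega_{\kappa,m}\to\omega_{\kappa,0}$ in $C^\infty_{loc}(Y)$.
\item If $n'=0$ and $G\subset Sp(n)$, then \textup{(H)} holds and every $\omega_{\kappa,m}$ is hyperk\"ahler.
\item If \textup{(H)} fails and $m>0$, no K\"ahler form on $Y$ with volume form $\pi^*\omega_0^N$ can be written $\omega_m+dd^c\psi$ on $V\setminus\Sigma$ with $\psi$ bounded above.
\end{enumerate}
\end{thrm}
Condition (H) also holds whenever $r\leq1$ or $G$ commutes with $T$. It fails for $T=(S^1)^2$ and the involution of $\C^2\times\C^2$ exchanging each $z_j$ with $z_j'$.

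The main theorem of \cite{auv1} is the case $N=2$. There the difference with the Taub-NUT metric and its first derivative are $O(R^{-3+\eps})$, with $R$ the distance to the origin, and the limit $m\to0$ is left open.
\begin{crl}\label{surfaces}
Let $g$ be an ALE Ricci-flat K\"ahler metric on the minimal resolution of $\C^2/\mathcal{D}_k$, and $\kappa$ its class. For $m>0$, the hyperk\"ahler metrics $\omega_{\kappa,m}$ satisfy $\nabla^l(\omega_{\kappa,m}-\omega_m)=O(R^{-3-l})$ for all $l\geq0$. They converge to $g$ in $C^\infty_{loc}$ as $m\to0$.
\end{crl}
In higher dimension, Theorem \ref{main} gives for instance:
\begin{itemize}
\item hyperk\"ahler metrics of volume growth $R^{3n}$ in every K\"ahler class of every projective crepant resolution of $\C^{2n}/(\mathcal{D}_k\wr\mathfrak{S}_n)$, among them the Hilbert scheme of $n$ points on Auvray's surface;
\item hyperk\"ahler metrics of growth $R^6$ on the resolutions of Bellamy and Schedler \cite{bs}, whose group lies in $\mathcal{D}_2\wr\mathfrak{S}_2$;
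\item Calabi-Yau metrics of growth $R^5$ on the projective crepant resolutions of $\C^3/G$, for every diagonal $G\subset SU(3)$.
\end{itemize}

For small classes the model can be much more general.
\begin{thrm}\label{general}
Let $(W,\omega_W)$ be a connected noncompact K\"ahler manifold of bounded geometry with a parallel holomorphic volume form. Let a finite group $G$ act effectively on $W$, preserving both structures. Assume that for some $\nu>2$,
\begin{equation}\label{thin}
 |\Sigma_1\cap B(x,R)|\leq CR^{-\nu}|B(x,R)|\qquad(x\in W,\ R\geq1).
\end{equation}
Let $\pi:Y\to W/G$ be a crepant resolution with finitely many exceptional prime divisors $E_j$, and let $D=-\sum a_jE_j$ be $\pi$-ample. Then for all small $s>0$, $Y$ carries a Ricci-flat K\"ahler form $\omega_W+dd^c\psi$ of bounded geometry, where $\psi$ has logarithmic poles with coefficients $sa_j$ along the $E_j$, and $|\nabla^l\psi|\leq C_l\delta^{2-\nu}$ on $\{\delta\geq1\}$. It is hyperk\"ahler if $W$ is hyperk\"ahler and $G$ is triholomorphic.
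\end{thrm}
For example, let $M$ be any ALF gravitational instanton, such as the Atiyah-Hitchin manifold. Its balls of radius $R\geq1$ have volume at least $cR^3$, so $W=M^n$ with $G=\mathfrak{S}_n$ satisfies \eqref{thin} with $\nu=3$. Hence the Hilbert scheme $M^{[n]}$ has complete hyperk\"ahler metrics.

Both theorems are proved by gluing, followed by a correction of the volume form. The error of the gluing keeps a fixed size all along $\Sigma$. We remove it with the next statement, which only asks for smallness on average.
\begin{thrm}\label{CY}
Let $(Y,\omega)$ be a connected noncompact K\"ahler manifold of dimension $N$ and of bounded geometry. Assume that on all balls $B=B(x,R)$,
\begin{equation}\label{PI}
 |B(x,2R)|\leq C|B|,\qquad \int_B|u-u_B|^2\leq CR^2\int_B|\nabla u|^2 ,
\end{equation}
where $u_B$ is the mean of $u$ on $B$. Let $f\in C^\infty_b$ satisfy, for some $\nu>2$,
\begin{equation}\label{morrey}
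 \fint_{B(x,R)}|f|\leq CR^{-\nu}\qquad(x\in Y,\ R\geq1).
\end{equation}
Then there is $\phi\in C_b^\infty$ with $\omega+dd^c\phi\geq c\,\omega$ and
\[
 (\omega+dd^c\phi)^N=e^f\omega^N,\qquad |\phi(x)|\leq C\int_0^\infty\Big(\fint_{B(x,R)}|f|\Big)R\,dR .
\]
All the bounds on $\phi$ depend only on the constants in the hypotheses. Any bounded smooth $\omega$-plurisubharmonic solution differs from $\phi$ by a constant.
\end{thrm}

\paragraph{Organization of the article.}
Part \ref{TN} studies the metrics $\omega_m$. Part \ref{appl} performs the gluing and deduces Theorems \ref{main} and \ref{general} from Theorem \ref{CY}. The latter is proved in part \ref{proofCY}, independently of the rest.

\medskip
We now place these results among earlier ones. In complex dimension two, existence is fully understood. Biquard and Minerbe \cite{bm} gave a gluing construction, and Auvray \cite{auv2} treated the deformations of $\C^2/\mathcal{D}_k$. ALF spaces were classified by Minerbe \cite{mine} and by Chen and Chen \cite{cc}, who obtain the rate $R^{-3}$ after a suitable diffeomorphism. By \cite{sz,ozu}, the ends of all complete hyperk\"ahler $4$-manifolds with finite $b_2$ are known. Corollary \ref{surfaces} only adds the rate in the holomorphic identification, and the limit $m\to0$.

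In higher dimension, the closest work is that of Min \cite{min}. He deforms the cone over a compact $3$-Sasakian manifold along one locally free circle action, and constructs ALF metrics in the compactly supported K\"ahler classes of crepant resolutions of finite quotients. For flat cones, Theorem \ref{main} removes the restrictions on the torus and on the class, and so allows the exceptional set to be noncompact. For $m=0$ existence is not new: metrics of Euclidean volume growth were built by Joyce \cite{joy}, by Conlon, Degeratu and Rochon \cite{cdr}, and in general by Liu \cite{liu}. When the torus acts on $Y$, quotient constructions are often available, as are Cherkis's bow varieties in the cyclic case \cite{nt}; we do not compare our metrics with those. Bielawski and Foscolo \cite{bf} predict ``quasi-ALF'' metrics on a related class of spaces.

Theorem \ref{CY} belongs to the line of Tian and Yau \cite{ty} and Hein \cite{hein}, where $f$ is required to decay at infinity. It uses their perturbed equation, and level sets in the manner of De Giorgi and Ko{\l}odziej \cite{kol}. The new step is a descent through scales in the $C^0$ estimate.

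Three questions remain open here. We do not treat cones other than quotients of flat space, so Min's theorem for non-flat cones is not contained in ours. We do not treat the deformations of $V/G$. Finally, when (H) fails we do not decide whether a solution with unbounded potential exists.

\section{Taub-NUT metrics on $\C^N$}\label{TN}

We need three facts about $\omega_m$: it has bounded geometry, its fixed loci are thin, and it has holomorphic coordinates of controlled growth. Since $\varphi_m(z)=m^{-1}\varphi_1(\sqrt m\,z)$, the metric $\omega_m$ is isometric to $m^{-1}\omega_1$, and it tends to $\omega_0$ in $C^\infty_{loc}$ as $m\to0$. In this part, $m=1$ unless otherwise stated.

\subsection{The potential and the quotient construction}

For $\zeta\in V$, write
\begin{gather*}
 q_j=(\zeta_j,\zeta_j'),\qquad \x_j=\big(|\zeta_j|^2-|\zeta_j'|^2,\,2\zeta_j\zeta_j'\big)\in\R^3,\\
 \mu(\zeta)=\sum_j\x_j\otimes\alpha_j=\big(y(\zeta),2w(\zeta)\big).
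\end{gather*}
Thus $q_j\mapsto\x_j$ is the Hopf map, and $|\x_j|=|q_j|^2$.

Let $\hat V=V\times T^{\C}\times\C^r$, with coordinates $(\zeta,\tau,w)$ and flat K\"ahler potential $|\zeta|^2+|\re\tau|^2+2|w|^2$. Apart from the passive factor $\C^{n'}$, it is hyperk\"ahler, with holomorphic symplectic form $\sum d\zeta_j\wedge d\zeta_j'+\sum d\tau_a\wedge dw_a$. The group $T^\C$ acts freely by $(\zeta,\tau,w)\mapsto(e^{-\xi}\zeta,\tau+\xi,w)$. The zero sets of the complex and of the full moment maps are
\[
 \mathcal{X}=\{w=w(\zeta)\},\qquad \mathcal{L}=\mathcal{X}\cap\{\re\tau=y(\zeta)\}.
\]
The map $z=e^\tau\zeta$ identifies $\mathcal{X}/T^\C$ with $V$. Each $T^\C$-orbit meets $\mathcal{L}$ where the potential is minimal. By \cite{hklr}, the quotient metric on $\mathcal{L}/T=V$ is therefore $\omega_1$. It is complete, and it is the product of a hyperk\"ahler metric with the flat $\C^{n'}$. Restricting to $\tau=0$ shows that its symplectic form is $\sum dz_j\wedge dz_j'$, so $\omega_1^N=\omega_0^N$.

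\begin{lem}\label{basic}
The metric $\omega_1$ has bounded curvature. The map $\zeta\mapsto z=e^{y(\zeta)}\zeta$ is a diffeomorphism of $V$ commuting with $T$ and $G$. In the coordinates $\zeta$, the volume form is $\det\big(1+2\sum_j|q_j|^2\alpha_j\otimes\alpha_j\big)\,d\zeta$.
\end{lem}
\prf For $\xi\in\ft$, the Killing field $K_\xi$ of $\hat V$ satisfies $|K_\xi|\geq c|\xi|$ and $|\nabla K_\xi|\leq C|\xi|$. The normal bundle of $\mathcal{L}$ is the orthogonal sum of the images of these fields under the three complex structures. So the second fundamental form of $\mathcal{L}$ and the O'Neill tensor of $\mathcal{L}\to V$ are bounded, and so is the curvature. The points $(\zeta,y(\zeta),w(\zeta))$ form a section of $\mathcal{L}\to V$, and $y\circ\gamma=\Ad_\gamma y$. The last formula is the Jacobian of $\zeta\mapsto z$, since $\det e^{y}=1$. \cqfd

\subsection{Distances and volumes}

In this section and the next, we use the coordinates $\zeta$. The Hopf map multiplies horizontal lengths by $2|q|$. Hence the horizontal lift of a segment $[\x,\tilde\x]$ has length at most
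\begin{equation}\label{hopf}
 |\tilde\x-\x|\int_0^1\big|\x+u(\tilde\x-\x)\big|^{-1/2}du\leq\frac{C|\tilde\x-\x|}{|\x|^{1/2}+|\tilde\x|^{1/2}} .
\end{equation}

\begin{lem}\label{dist}
The $T$-orbits have bounded diameter. Writing $\tilde\mu=\mu(\tilde\zeta)$, one has $d(\zeta,\tilde\zeta)\leq C(|\tilde\zeta-\zeta|+|\tilde\mu-\mu|)$. Conversely, some $\zeta^*\in T\tilde\zeta$ satisfies $|\zeta^*-\zeta|+|\tilde\mu-\mu|\leq Cd(\zeta,\tilde\zeta)$.
\end{lem}
\prf An orbit is described in $\mathcal{L}$ by varying $\operatorname{Im}\tau$ alone, which gives the first claim. The last one follows by lifting a minimising geodesic horizontally to $\mathcal{L}$.

For the second, note that a path has length at most $C\int(|\dot\zeta|+|\dot\mu|)$. Move $\zeta''$ and each $\x_j$ along segments, lifting the latter horizontally. Then $\mu$ moves along a segment, and by \eqref{hopf} $q_j$ travels at most $C|\tilde q_j-q_j|$. It ends on the Hopf circle of $\tilde q_j$. Reach $\tilde q_j$ along the shorter arc, which leaves $\mu$ fixed. \cqfd

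Given finitely many vectors, each with an assigned size, go through them by decreasing size and keep those that are not in the span of the earlier ones. We call the result an \emph{adapted basis}. Every discarded vector is a combination of basis vectors of at least its size.

\begin{lem}\label{lower}
For $R\geq1$ and all $x$, $|B(x,R)|\geq cR^{2N-r}$. In particular $\omega_1$ has bounded geometry.
\end{lem}
\prf Let $x$ have coordinates $\zeta$, and let $(\alpha_i)_{i\in\mathcal{B}}$ be a basis of $\R^r$ adapted to the sizes $|q_j|$. Choose freely $\tilde\zeta''$, the $\tilde q_j$ for $j\notin\mathcal{B}$, and $\tilde\mu$, each within $R$ of its value at $\zeta$. These choices determine $\tilde\x_i$ for $i\in\mathcal{B}$. As the basis is adapted, $|\tilde\x_i-\x_i|\leq CR(|q_i|+R)$. Let $\tilde q_i$ be a point over $\tilde\x_i$ nearest to $q_i$. By \eqref{hopf}, $|\tilde q_i-q_i|\leq CR$. So by Lemma \ref{dist}, the union $U$ of the orbits $T\tilde\zeta$ lies in $B(x,CR)$.

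The volume form is at least $c\prod_{i\in\mathcal{B}}|q_i|^2d\zeta$ by Lemma \ref{basic}. Moreover $|q_i|^2dq_i=c\,d\x_i\,d\theta_i$, with $\theta_i$ the angle along the Hopf circle, measured from the nearest point. The torus acts transitively on these $r$ angles, and preserves the measure in the other variables. Thus $|U|\geq cR^{2N-4r}R^{3r}$, and volume comparison replaces $CR$ by $R$.

With Lemma \ref{basic}, this bounds the injectivity radius below \cite{cgt}. Ricci-flatness then bounds the derivatives of the curvature. \cqfd

\begin{lem}\label{cover}
Let $Z\subset V$ be semialgebraic and $T$-invariant, with $\dim(Z/T)=e$. For $R\geq1$, the set $Z\cap B(x,R)$ is covered by $CR^e$ unit balls. In particular $|B(x,R)|\leq CR^{2N-r}$.
\end{lem}
\prf By Lemma \ref{dist}, every orbit meeting $Z\cap B(x,R)$ meets
\[
 Z'=\{\tilde\zeta\in Z:\ |\tilde\zeta-\zeta|+|\tilde\mu-\mu|\leq CR\}.
\]
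Semialgebraic choice, with $(\zeta,R)$ as parameters, gives $Z''\subset Z'$ meeting once each orbit that meets $Z'$. This set has dimension at most $e$, and complexity bounded independently of $(\zeta,R)$. The graph of $\mu$ over $Z''$ lies in a Euclidean ball of radius $CR$. Now a semialgebraic set of dimension $e$ and bounded complexity in such a ball is covered by $CR^e$ Euclidean unit balls \cite[ch.~5]{yc}. We conclude by Lemma \ref{dist}. \cqfd

\subsection{Size of the fixed loci}

\begin{prop}\label{fixed}
If \textup{(H)} holds, then $\omega_m$ satisfies \eqref{thin} with $\nu=3$, uniformly for $m\in[0,1]$. If $\gamma$ violates \textup{(H)}, then $\gamma\notin Sp(n)$, and for large $R$ the set $\Fix\gamma\cap B(0,R)$ contains $cR^{2N-r-2}$ points at mutual distance at least $1$.
\end{prop}
\prf Let $\gamma\neq1$, and let $S=\Fix\gamma$ have complex codimension $b$. As $\det\gamma=1$, $b\geq2$. Let $\ft_0$ and $\ft_1$ be the kernel and the image of $\Ad_\gamma-1$, and $a=\dim\ft_1$. The subalgebra $\fk$ acting trivially on $S$ splits as $\fk_0\oplus\fk_1$ with $\fk_i\subset\ft_i$; let $k_i=\dim\fk_i$. Since $\exp\ft_0$ preserves $S$,
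\[
 \dim(TS/T)\leq 2N-2b-(r-a-k_0).
\]
The weights span $\ft^*$ and come in opposite pairs. So the space $V^\fk\supset S$ of vectors killed by $\fk$ has complex codimension at least $2(k_0+k_1)$. For generic $\zeta\in S$, the subspace $\ft_1^\C\zeta$ of $V^\fk$ has dimension $a-k_1$. It lies in the image of $\gamma-1$, so it meets $S$ trivially. Therefore $b\geq a+2k_0+k_1$, and
\[
 2N-r-\dim(TS/T)\geq 2b-a-k_0\geq b+k_0+k_1 .
\]
This is at least $3$, unless $b=a=2$.

\emph{Assume \textup{(H)}.} By Lemmas \ref{lower} and \ref{cover}, \eqref{thin} holds for $m=1$. The set $S$ is linear, of real codimension at least $4$, in exponential charts centred on it. So for $\eps\leq1$, its $\eps$-neighbourhood fills a fraction at most $C(\eps/R)^4$ of $B(x,R)$ if $\eps\leq R\leq1$, and at most $C\eps^4R^{-3}$ if $R\geq1$. Both are at most $C(\eps/R)^3$. Taking $\eps=\sqrt m$ gives the uniform statement, the case $m=0$ being clear.

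\emph{Assume $b=a=2$.} Then $\fk=0$, and $\ft_1^\C\zeta$ is the whole image of $\gamma-1$. If $\gamma$ were in $Sp(n)$, this image would be a symplectic subspace. But $\ft^\C\zeta$ is isotropic, so $\gamma\notin Sp(n)$.

Let $T_1=\exp\ft_1$, and let $y_1$ be the $\ft_1$-component of $y$; it vanishes on $S$. By the Kempf-Ness theorem, $V/\!/T_1^\C=\{y_1=0\}/T_1$. The map from $S$ to this variety is proper. It is dominant, because $V=S\oplus\ft_1^\C\zeta$. It is thus onto, that is, $\{y_1=0\}=T_1S$. By \eqref{hopf} and Lemma \ref{dist}, the set $\{|y_1|\leq1\}$ then lies within bounded distance of $S$. Repeating the proof of Lemma \ref{lower} at $x=0$ with the constraint $|\tilde y_1|\leq1$ gives $|\{|y_1|\leq1\}\cap B(0,R)|\geq cR^{2N-r-2}$. The claim follows. \cqfd

\subsection{Holomorphic coordinates of controlled growth}

The next proposition is what will let us reach large K\"ahler classes.
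\begin{prop}\label{growth}
There is $C$ with the following property, for all $m\in[0,1]$ and $x\in V$. Let $d$ be the $\omega_m$-distance to $x$. There are a holomorphic map $F_x:V\to T_xV$, equivariant under the stabiliser of $x$, and a continuous function $\rho_x$, such that $dF_x(x)=\mathrm{id}$ and
\[
 dd^c\rho_x\leq\omega_m,\qquad 0\leq\rho_x\leq Cd^2,\qquad |F_x|\leq Cd\,(1+d)^C\exp\big(C\sqrt{\rho_x}\big).
\]
\end{prop}
\prf For $m=0$, take $F_x(z)=z-x$ and $\rho_x=0$. The inequalities survive when the metric is scaled up, so we may assume $m=1$. Let $t(z)$ be the minimiser in the definition of $\varphi_1(z)$. Write $x=e^{t_x}\zeta$ with $t_x=t(x)$, and $u=e^{-t_x}z$. Lifting a geodesic from $x$ to $z$ horizontally gives
\begin{equation}\label{lift}
 u=e^\tau\tilde\zeta,\qquad \re\tau=t(z)-t_x,\qquad |\tau|+|\tilde\zeta-\zeta|+|w(z)-w(x)|\leq Cd .
\end{equation}

\emph{The weight.} By Kiselman's minimum principle \cite{kis}, the function
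\[
 \varphi^x(z)=\min_t\Big(|e^{-t}z|^2+|t|^2-\tfrac12|t-t_x|^2\Big)+2|w(z)|^2
\]
is plurisubharmonic (psh). So $\rho_x=\varphi_1-\varphi^x$ satisfies $dd^c\rho_x\leq\omega_1$. The function $|e^{-t}z|^2+|t|^2$ exceeds its minimum by at least $|t-t(z)|^2$. Hence
\[
 \tfrac12|t(z)-t_x|^2\leq\rho_x(z)\leq|t(z)-t_x|^2\leq Cd^2 .
\]
Note that $\rho_x$ is invariant under the stabiliser of $x$.

\emph{The map.} Number the coordinates from $1$ to $N$, with weights $\beta_1,\dots,\beta_N$. Let $J=\{j:|\zeta_j|\geq1\}$, and let $\mathcal{B}\subset J$ index a basis of the span of $(\beta_j)_{j\in J}$ adapted to the sizes $|\zeta_j|$. Each $j\in J\setminus\mathcal{B}$ gives an integer relation $\sum_lb_l\beta_l=0$ with $b_j\neq0$, whose other indices $l$ lie in $\mathcal{B}$ and satisfy $|\zeta_l|\geq|\zeta_j|$. These relations can be taken from a fixed finite list. Write $b=b^+-b^-$, and consider the polynomials
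\begin{gather*}
 w(z)-w(x),\qquad \frac{u_l-\zeta_l}{\max(1,|\zeta_l|)}\quad(1\leq l\leq N),\\
 \Pi_j=|\zeta_j|\Big(\prod_l(u_l/\zeta_l)^{b_l^+}-\prod_l(u_l/\zeta_l)^{b_l^-}\Big)\quad(j\in J\setminus\mathcal{B}).
\end{gather*}
By \eqref{lift}, each is bounded by $Cd(1+d)^Ce^{C|\re\tau|}$. For $\Pi_j$ this holds because its two monomials have the same weight, and $|\tilde\zeta_l/\zeta_l-1|\leq Cd/|\zeta_j|$ for the indices involved.

Suppose their differentials at $x$ are all at most $1$ on a vector $\dot u$. Choose $\dot\tau$ with $\beta_i\cdot\dot\tau=\dot u_i/\zeta_i$ for $i\in\mathcal{B}$ and $|\dot\tau|\leq C$. Set $\dot\zeta_l=\dot u_l-(\beta_l\cdot\dot\tau)\zeta_l$. Then $\dot\zeta_i=0$ for $i\in\mathcal{B}$, and $|\dot\zeta_l|\leq C$ for $l\notin J$. For $j\in J\setminus\mathcal{B}$ we have $|b_j\dot\zeta_j|=|d\Pi_j(\dot u)|\leq1$. So $(\dot\zeta,\dot\tau,\dot w)$ is a tangent vector to $\mathcal{X}$ of bounded length, at a point of $\mathcal{L}$, which projects to $\dot u$. Thus $|\dot u|_{\omega_1}\leq C$.

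A bounded linear combination of our polynomials therefore has differential $\mathrm{id}$ at $x$. Averaging it over the stabiliser gives $F_x$. \cqfd

\section{Application to crepant resolutions}\label{appl}

\subsection{Description of the program}

We work in the setting of Theorem \ref{general}, and write $E=\bigcup E_j$. The program has three steps:
\begin{enumerate}
\item equip $Y$ with a uniform atlas;
\item build a K\"ahler form of bounded geometry in the required class, equal to $\omega_W$ outside some $\Sigma_L$;
\item correct its volume form with Theorem \ref{CY}.
\end{enumerate}

For Theorem \ref{main} we take $(W,\omega_W)=(V,\omega_m)$. A mass $m>1$ can be absorbed in the scalar product of $\ft$, so we assume $m\in[0,1]$. By part \ref{TN}, all constants below are then independent of $m$.

In that case $Y\setminus E=(V\setminus\Sigma)/G$ has no real $H^2$, so the $E_j$ span $H^2(Y,\R)$. Rational classes near $\kappa$ are positive near the compact fibre $\pi^{-1}(0)$, hence $\pi$-ample by homogeneity. Thus $\kappa$ is a positive combination of $\pi$-very ample divisors $-\sum a_jE_j$, and for these all the $a_j$ are positive. The forms sought in step 2 can be combined convexly. It is therefore enough to carry out step 2 for $sD$, with $D$ an integral $\pi$-very ample divisor. We need all $s>0$ for Theorem \ref{main}, and small $s$ for Theorem \ref{general}.

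\subsection{Uniform local models}

For $x\in W$, bounded geometry and averaging give a uniformly bounded holomorphic map $F_x$ from a ball of uniform radius about $x$ to $T_xW$. It is equivariant under the stabiliser, with $F_x(x)=0$ and $dF_x(x)=\mathrm{id}$. When $W=V$, we take the map of Proposition \ref{growth}. By Cauchy's estimates, $F_x$ is a uniform chart on a smaller ball.

\begin{lem}
There is a $G$-invariant family of balls $U_i=B(x_i,\eps_i)$, with $c\leq\eps_i\leq1/100$ and bounded overlap, such that the balls $B(x_i,\eps_i/10)$ cover $W$. Each $U_i$ lies in the chart $F_i=F_{x_i}$, and $d(U_i,\gamma U_i)\geq\eps_i$ whenever $\gamma$ is not in the stabiliser $H_i$ of $x_i$.
\end{lem}
\prf Let $\eta_l=10^{-3l}\eta_0$, with $\eta_0$ small. Given $z$, some interval $[\eta_{l+1},\eta_l)$ with $0\leq l<|G|$ contains none of the numbers $d(z,\gamma z)$. The elements moving $z$ by less than $\eta_{l+1}$ then form a subgroup $H$. The centre of mass $x$ of $Hz$ is fixed by $H$ and lies within $2\eta_{l+1}$ of $z$. Take $\eps=\eta_l/10$. Finally, for each $l$, keep a maximal $G$-invariant $\eps/50$-separated set of these centres. \cqfd

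We recall the theorem of Ito and Reid \cite{ir}. Let $H\subset SU(N)$ be finite. An element $\gamma$ is \emph{junior} if its eigenvalues are $e^{2\pi ib_l}$ with $0\leq b_l<1$ and $\sum b_l=1$. In eigencoordinates, put $\|z\|_\gamma=\max_{b_l>0}|z_l|^{1/b_l}$. The exceptional prime divisors of a crepant resolution of $\C^N/H$ correspond to the conjugacy classes of junior elements. The divisor $E_\gamma$ is the one extracted by the blow-up with weights $b_l$. Near its generic point, a local equation of $E_\gamma$ has modulus comparable to $\|z\|_\gamma$.

If a holomorphic map $F$ commutes with $\gamma$, then locally along $\Fix\gamma$,
\begin{equation}\label{equiv}
 \|F(z)\|_\gamma\leq C\|z\|_\gamma .
\end{equation}
Indeed, each monomial in the $l$-th component of $F$ has weight congruent to $b_l$ modulo $1$, hence at least $b_l$.

Now $Y$ is the blow-up of $\pi_*\mathcal{O}(D)$. In the chart $F_i$, this ideal consists of the $H_i$-invariant functions that are $O(\|z\|_\gamma^{a_\gamma})$ for each junior $\gamma\in H_i$, where $a_\gamma$ is the corresponding coefficient $a_j$. It is generated by a tuple $P_i$ of invariant polynomials, which depends only on the representation of $H_i$ and on the $a_\gamma$. So only \emph{finitely many local models} of $Y$ occur. Let $p_i$ be a tuple generating the invariant polynomials. Then $(p_i,[P_i])$ embeds the model in the product of an affine and a projective space.

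We shall often use the maximum principle on small discs whose boundaries avoid $E$. As there are finitely many models, it gives:
\begin{itemize}
\item[(M)] on a local model, a psh function is bounded above, over a slightly smaller chart, by its supremum on a fixed compact set disjoint from $E$.
\end{itemize}

The transition maps between the charts $F_i$ form a normal family of equivariant maps. Their lifts to the models are also uniformly bounded with all derivatives. To see this, let $\Phi_k\to\Phi$ be a convergent sequence of them, and $\sigma$ a local generator of $\mathcal{O}(D)$ on the source model. The holomorphic functions $(P\circ\Phi_k)/\sigma$ converge off $E$, hence everywhere by (M). Their limits have no common zero, because $\Phi$ and $\Phi^{-1}$ preserve the ideals by \eqref{equiv}. So the lifts converge smoothly.

This gives a uniform atlas on $Y$, to which the words ``uniformly smooth'' will refer. Fix a uniformly smooth and uniformly positive Hermitian form $\omega_Y$. Since $\pi$ is crepant, $\pi^*\omega_W^N$ is a uniformly smooth and uniformly positive volume form.

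Choose an invariant partition of unity $(\chi_i)$ built from smooth functions of the $p_i\circ F_i$. It is uniformly smooth both on $W$ and on $Y$. Set
\[
 \ell_i=\log|P_i\circ F_i|^2,\qquad \ell=\sum\chi_i\ell_i ,
\]
with $P_i=1$ when $H_i$ is trivial. Then $\ell$ is supported in $\Sigma_{1/2}$ and has logarithmic poles with coefficients $a_j$ along the $E_j$.
\begin{lem}\label{small}
On $Y\setminus E$, $dd^c\ell\geq c\,\omega_Y-C\omega_W$.
\end{lem}
\prf Since $(p_i,[P_i])$ is an embedding and $p_i$ is Lipschitz, each $\ell_i$ satisfies this inequality. The differences $\ell_j-\ell_i$ are uniformly smooth on $Y$. Moreover $d\chi_j\wedge d^c\chi_j$ and $\pm dd^c\chi_j$ are at most $C\omega_W$. By the Cauchy-Schwarz inequality, the terms containing derivatives of the $\chi_j$ are therefore bounded by $\eps\omega_Y+C_\eps\omega_W$, for any $\eps>0$. \cqfd

\subsection{Gluing the K\"ahler metrics}

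\begin{prop}\label{glue}
Let $\psi$ be a $G$-invariant quasi-psh function on $W$. Assume that $\psi-s\ell$ is bounded and that $\omega_W+dd^c\psi\geq c\,\omega_Y$ on $Y\setminus E$. Then there is $\hat\psi$, supported in some $\Sigma_L$, with $\hat\psi-s\ell$ bounded, such that $\hat\omega=\omega_W+dd^c\hat\psi$ extends to a uniformly smooth and uniformly positive K\"ahler form on $Y$.
\end{prop}
\prf We run the regularisation of B{\l}ocki and Ko{\l}odziej \cite{bk} with uniform constants. On each coordinate ball of $Y$, set
\[
 u_i=\varphi_i+\psi-s\sum a_j\log|\sigma_j|^2,
\]
where $\varphi_i$ is a uniformly bounded invariant local potential of $\omega_W$, and the $\sigma_j$ are local equations of the $E_j$. The $u_i$ are uniformly bounded, so they extend across $E$ with $dd^cu_i\geq c\,\omega_Y$. Their differences are pluriharmonic and uniformly smooth.

Let $u_{i,\eps}$ be the supremum of $u_i$ over coordinate balls of radius $\eps$. It is uniformly strictly psh, and $C/\eps$-Lipschitz. It is convex in $\log\eps$, so $0\leq u_{i,A\eps}-u_{i,\eps}\leq C_A/|\log\eps|$ for any $A>1$. As the transition maps are uniformly bi-Lipschitz, it follows that
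\[
 \big|(u_{i,\eps}-u_i)-(u_{j,\eps}-u_j)\big|\leq C/|\log\eps|
\]
on overlaps. The same holds for the convolutions $\tilde u_i$ of the $u_{i,\eps}$ at scale $\eps^2$.

Let $\beta_i$ be uniformly smooth, equal to $0$ on smaller balls that still cover $Y$, and to $-1$ near the boundary of the $i$-th ball. Fix $\eta>0$ so small that the $\tilde u_i+\eta\beta_i$ remain uniformly strictly psh. Then take $\eps$ small compared to $\eta$. The regularised maximum $v$ of the functions $\tilde u_i-u_i+\eta\beta_i$ (see \cite[I.5.E]{dem}) is well defined and bounded. Each $u_j+v$ is uniformly smooth and uniformly strictly psh. So $\omega'=\omega_W+dd^c(\psi+v)$ has the required properties, except for the support.

Outside $\Sigma_1$, the function $\psi+v$ is in $C_b^\infty$. Let $\chi$ be an invariant cut-off function, equal to $1$ on $\Sigma_{L/2}$ and to $0$ outside $\Sigma_L$, with derivatives $O(1/L)$. For $\hat\psi=\chi(\psi+v)$ we get $\hat\omega=\chi\omega'+(1-\chi)\omega_W+O(1/L)$. This is uniformly positive for $L$ large. \cqfd

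By Lemma \ref{small}, the proposition applies to $\psi=s\ell$ when $s$ is small. This completes step 2 for Theorem \ref{general}.

\subsection{Reaching every K\"ahler class}

Here $(W,\omega_W)=(V,\omega_m)$.
\begin{prop}\label{large}
For every $\eps>0$, there is a $G$-invariant quasi-psh function $\psi$ with $dd^c\psi\geq-\eps\omega_m$ and $\psi-\ell$ bounded.
\end{prop}
Given $s>0$, choose $s_0<s$ and $\eps$ small. By Lemma \ref{small}, Proposition \ref{glue} then applies to $(s-s_0)\psi+s_0\ell$. So step 2 holds for all $s$.

\medskip
\prf It is enough to obtain $dd^c\psi\geq-C_0\eps\omega_m$ with $C_0$ independent of $\eps$. The other constants may depend on $\eps$. Let $\varrho_x$ be a small multiple of $\rho_x+\tilde d_x$, with $\tilde d_x$ a smoothed distance to $x$. By Proposition \ref{growth}, $dd^c\varrho_x\leq\eps\omega_m$, the function $\varrho_x$ is bounded on $B(x,1)$, and for every $k$
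\begin{equation}\label{dominate}
 k\log(1+|F_x|)-\varrho_x\leq C_k\quad\text{on }V,
\end{equation}
uniformly in $x$.

\emph{First step: a pole along one fixed space.} Let $\gamma\neq1$, $S=\Fix\gamma$, and let $d_S$ be the distance to $S$. For $x\in S$, the function $\log|(1-\gamma)F_x|^2-\varrho_x$ is $\eps\omega_m$-psh and uniformly bounded above. It has a logarithmic pole along all of $S$, on which $(1-\gamma)F_x$ vanishes. By the Schwarz lemma in uniform charts, it is at most $\log d_S^2+C$ near $S$, uniformly in $x$. It is at least $\log d_S^2-C$ at the nearby points whose closest point in $S$ is $x$.

The upper envelope $u$ of these functions is thus $\eps\omega_m$-psh and bounded above. It equals $\log d_S^2+O(1)$ on $\{d_S<\eta\}$, for a uniform $\eta>0$. On $\{d_S>\eta/2\}$, replace $u$ by $\max(u,-C')$, with $C'$ so large that nothing changes where $d_S<\eta$. We obtain $u_\gamma$ with
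\[
 dd^cu_\gamma\geq-\eps\omega_m,\qquad u_\gamma=\log\min(1,d_S^2)+O(1).
\]

\emph{Second step: the exact poles.} Let $K=|G|\max a_j$. For each chart, define on the whole of $V$
\[
 v_i=\log|P_i\circ F_i|^2+K\sum_{\gamma\notin H_i}u_\gamma-\varrho_{x_i},\qquad \tilde v_i=\max_{g\in G}v_i\circ g .
\]
These functions are $(K|G|+1)\eps\omega_m$-psh, and uniformly bounded above by \eqref{dominate}. On $U_i$ we have $v_i=\ell+O(1)$, since $U_i$ stays away from $\Fix\gamma$ for $\gamma\notin H_i$.

Let $\gamma\in G$ be junior. Then $v_i\leq a_\gamma\log\|z\|_\gamma^2+O(1)$ locally along $\Fix\gamma$. If $\gamma\in H_i$, this comes from the first term, by \eqref{equiv}. If not, it comes from $Ku_\gamma$, because every nonzero $b_l$ is at least $1/|G|$. Conjugate elements have the same $a_\gamma$, so $\tilde v_i$ obeys the same bounds.

Hence on every local model, $\tilde v_i-\sum a_j\log|\sigma_j|^2$ is bounded above near the generic points of $E$. After adding a bounded multiple of a local potential of $\omega_m$, it extends to a psh function. By (M), $\tilde v_i\leq\ell+C$ with $C$ independent of $i$. The upper envelope $\psi$ of the $\tilde v_i$ has the required properties. \cqfd

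\subsection{Making the metric Ricci-flat on the whole $Y$}

Let $\hat\omega=\omega_W+dd^c\hat\psi$ be the form produced by step 2. It has bounded geometry. The function $f=\log(\pi^*\omega_W^N/\hat\omega^N)$ is in $C_b^\infty$, and is supported over $\Sigma_L$.

The Ricci-flat manifold $W$ satisfies \eqref{PI}, and so does its finite quotient $W/G$. The sets $U_i/H_i$ and their preimages in $Y$ have comparable diameters and volumes. So $\pi$ is a quasi-isometry which preserves the volumes of unit balls up to bounded factors. By Coulhon and Saloff-Coste \cite{csc}, such maps preserve \eqref{PI} at large scales, and bounded geometry gives it at small scales. For the same reason, \eqref{thin} implies \eqref{morrey}.

Theorem \ref{CY} now gives a form $\omega=\hat\omega+dd^c\phi$ of bounded geometry with $\omega^N=\pi^*\omega_W^N$. It is Ricci-flat. In view of the support of $f$, we have $|\phi|\leq C(1+\delta)^{2-\nu}$. Outside $\Sigma_L$, the function $\phi$ solves the linear equation $dd^c\phi\wedge\sum_j\omega^j\wedge\hat\omega^{N-1-j}=0$, whose coefficients are in $C_b^\infty$. Schauder estimates give the same decay for its derivatives. We set $\psi=\hat\psi+\phi$.

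\medskip
Suppose that $W$ is hyperk\"ahler, $N=2n$, and that $G$ preserves its holomorphic symplectic form $\Omega$. Invariant holomorphic forms extend to any resolution of a quotient singularity. So $\Omega$ is holomorphic on $Y$, and it is bounded by (M).

At each point, write $\Omega=\sum_{j=1}^n\lambda_j\,e_{2j-1}\wedge e_{2j}$ in an $\omega$-unitary coframe, with $\lambda_j\geq0$. We normalise $\Omega$ so that all $\lambda_j$ equal $1$ for $\omega_W$. The volume equation gives $\prod\lambda_j=1$, so $u=\sum\lambda_j^2-n\geq0$. By the Bochner formula, $\Delta u$ is a positive multiple of $|\nabla\Omega|^2$. Moreover $u$ is bounded and tends to $0$ as $\delta\to\infty$. By \eqref{thin}, its averages over $B(x,R)$ tend to $0$ as $R\to\infty$. The mean value inequality forces $u=0$. So $\Omega$ is parallel and all $\lambda_j=1$, which means that $\omega$ is hyperk\"ahler.

This proves Theorem \ref{general}. With Lemmas \ref{lower} and \ref{cover}, Proposition \ref{fixed}, and the uniqueness in Theorem \ref{CY}, it also proves points 1, 2 and 4 of Theorem \ref{main}.

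\subsection{Conclusion of the program}

\paragraph{The limit $m\to0$.}
The bounds on $\omega_{\kappa,m}$ and on $\psi_m-\ell$ are uniform for $m\in[0,1]$, in the atlas attached to $\omega_m$. Over a given compact set, and for $m$ small, the transition maps between this atlas and that of $\omega_0$ are bounded by constants independent of the compact set. So any sequence $m\to0$ has a subsequence along which $\omega_{\kappa,m}$ converges in $C^\infty_{loc}(Y)$. The limit is a K\"ahler form $\omega_0+dd^c\psi_\infty$ with volume form $\pi^*\omega_0^N$, and $\psi_\infty-\psi_0$ is bounded. By point 2 it equals $\omega_{\kappa,0}$. This proves point 3.

\paragraph{Proof of Corollary \ref{surfaces}.}
Here $\Sigma=\{0\}$, and the Taub-NUT curvature is $O(R^{-3})$. At a point at large distance $R$, pull everything back by the exponential map to a ball of radius $cR$, and rescale that ball to unit size. The background metric is then uniformly smooth. The function $R^{-2}\psi_m$ is bounded and solves a uniformly elliptic Monge-Amp\`ere equation. The Evans-Krylov estimate, followed by Schauder estimates for the linear equation above, gives $R^l|\nabla^l\psi_m|\leq C_l\sup|\psi_m|\leq C_l/R$, the supremum being over the ball.

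It remains to identify $g$ with $\omega_{\kappa,0}$. Near infinity, the K\"ahler form of $g$ is $dd^c(|z|^2+O(|z|^{-2}))$ by \cite[\S8.2]{joy}. Since $H^1(Y,\mathcal{O})=0$, the two forms differ by $dd^cu$. Near infinity, $u$ is the sum of a bounded function and a pluriharmonic one. The latter extends to $Y$ by Hartogs's theorem, so we may take $u$ bounded and apply point 2. \cqfd

\paragraph{Necessity of (H).}
We may take $m=1$. Let $\gamma$ violate (H), let $S=\Fix\gamma$, and suppose that $\psi$ is as in point 5. The function $\varphi_1+\psi$ extends to a psh function on $V$. Its coefficients along the $E_j$ are those of a K\"ahler class, so they are positive. Hence it has a positive Lelong number at generic points of $S$, and at least the same one at all points of $S$.

By the arithmetic-geometric mean inequality, $\psi$ is subharmonic for $\omega_1$. In a uniform chart centred on $S$, the monotonicity of Lelong numbers shows that $\Delta\psi$ gives the ball of radius $\eps$ a mass at least $c\eps^{2N-2}-C\eps^{2N}$. Fix $\eps$ small. By Proposition \ref{fixed}, $\Delta\psi$ gives $B(0,R)$ a mass $\mathfrak{m}(R)\geq cR^{2N-r-2}$ for large $R$.

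On the other hand, $\psi$ is bounded above, so the Green potential of $\Delta\psi$ is finite almost everywhere. By the Li-Yau lower bound for the Green function \cite{ly}, this means
\[
 \int_1^\infty\frac{\mathfrak{m}(R)}{|B(0,R)|}\,R\,dR<\infty .
\]
But the integrand is at least $c/R$ for large $R$, by Lemma \ref{cover}. This contradiction proves point 5, and completes the proof of Theorem \ref{main}. \cqfd

\section{Proof of Theorem \ref{CY}}\label{proofCY}

\subsection{The method}

Write $\omega_\phi=\omega+dd^c\phi$. By Cheng and Yau \cite{cy}, for each $\lambda\in(0,1]$ the equation
\begin{equation}\tag{$E_\lambda$}
 \omega_\phi^N=e^{f+\lambda\phi}\omega^N
\end{equation}
has a solution $\phi\in C_b^\infty$, with $\omega_\phi$ uniformly equivalent to $\omega$ and $\lambda|\phi|\leq\sup|f|$. We bound $\phi$ independently of $\lambda$, and then let $\lambda\to0$.

We use three standard consequences of \eqref{PI}, for which see \cite{sc}. The first is the Faber-Krahn inequality: there is $\theta\in(0,1]$ such that, for Lipschitz $h$ supported in $B=B(x,L)$,
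\begin{equation}\label{FK}
 \int h^2\leq CL^2\Big(\frac{|\{h\neq0\}|}{|B|}\Big)^{\theta}\int|\nabla h|^2 .
\end{equation}
The second is the weak Harnack inequality for nonnegative superharmonic functions. The third is the bound $C\int_{d(x,x')}^\infty R\,|B(x,R)|^{-1}dR$ for the Green function of any uniformly elliptic symmetric operator in divergence form.

We also use Stampacchia's lemma. If $\alpha\geq0$ is nonincreasing and
\begin{equation}\label{stamp}
 b^2\alpha(a+b)\leq K\alpha(a)^{1+\theta}\qquad(a\geq a_1,\ b>0),
\end{equation}
then $\alpha(a_1+b)=0$ for $b^2=C_\theta K\alpha(a_1)^\theta$.

\subsection{$C^0$ estimates}

We start with an inequality of Fefferman-Phong type \cite{fef}.
\begin{lem}\label{trace}
For compactly supported Lipschitz $h$, $\int h^2|f|\leq C\int|\nabla h|^2$.
\end{lem}
\prf Let $h_R(x)$ be the mean of $h$ on $B(x,R)$. For $R\geq1$, cover $Y$ by balls $B_i$ of radius $R$ whose triples have bounded overlap. By \eqref{PI}, $|h_R-h_{2R}|^2\leq CR^2\fint_{3B_i}|\nabla h|^2$ on $B_i$. With \eqref{morrey}, this gives
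\[
 \int|h_R-h_{2R}|^2|f|\leq CR^{2-\nu}\int|\nabla h|^2 .
\]
Similarly $\int|h-h_1|^2|f|\leq C\int|\nabla h|^2$, as $f$ is bounded. Since $Y$ has infinite volume, $h_R\to0$ pointwise. Sum over $R=2^k$ in $L^2(|f|)$, and use Fatou's lemma. \cqfd

Let $M=\max(2,\sup|\phi|)$. In what follows, constants depend neither on $M$ nor on $\lambda$. Given $x$ and a large $L$, let $B=B(x,L)$. Choose $\eta:Y\to[0,1]$, equal to $0$ on $B(x,L/2)$ and to $1$ outside $B$, with $|\nabla\eta|+|\nabla^2\eta|\leq C/L$. For $a\geq0$ and either sign, the function
\[
 h_a=(\pm\phi-a-M\eta)_+
\]
is supported in $\overline B$ and is at most $M$.

\begin{lem}\label{energy}
There is $C_0$ such that for $L\geq C_0M$, the function $h=h_a$ satisfies
\begin{equation}\label{E}
 \int|\nabla h|^2+\lambda\int h^2\leq C\int h|f|+CM^3L^{-2}\,|\{h>0\}| .
\end{equation}
\end{lem}
\prf Let $v=\pm(a+M\eta)$. For $C_0$ large, $\omega_v\geq\omega/2$. So the closed form $\mathcal{T}=\sum_j\omega_\phi^j\wedge\omega_v^{N-1-j}$ is at least $c\,\omega^{N-1}$. On $\{h>0\}$ we have $\phi-v=\pm h$, and Stokes's theorem gives
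\[
 c\int|\nabla h|^2\leq\int dh\wedge d^ch\wedge\mathcal{T}=\mp\int h\,(\omega_\phi^N-\omega^N)\pm\int h\,(\omega_v^N-\omega^N).
\]
On $\{h>0\}$ we also have $\pm\phi\geq h$, so $\mp(e^{f+\lambda\phi}-1)\leq C|f|-c\lambda h$. Next,
\[
 \pm(\omega_v^N-\omega^N)=NM\,dd^c\eta\wedge\omega^{N-1}+O(M^2L^{-2})\,\omega^N .
\]
The remainder contributes at most $CM^3L^{-2}|\{h>0\}|$. After an integration by parts, the first term contributes at most $CML^{-1}\int|\nabla h|$, which we absorb by Young's inequality. \cqfd

\begin{prop}
There is a bound on $\sup|\phi|$ independent of $\lambda$.
\end{prop}
\prf We may assume $\nu\leq3$. Set $\beta=(\nu-2)/2$ and $\tau=\beta\theta/4$, and let
\[
 A(a,L)=\sup_{x}\frac{|\{|\phi|>a\}\cap B(x,L)|}{|B(x,L)|} .
\]
We show that $|\phi|$ is bounded off a sparse set at a scale polynomial in $M$, and then that it is $O(\log M)$ everywhere.

\emph{First step: very large scales.} By \eqref{E} and \eqref{morrey}, $\lambda\fint_Bh_0^2\leq CM^3L^{-2}$. So $A(1,L/2)\leq C\lambda^{-1}M^3L^{-2}$. Hence $A(1,L)\leq L^{-\beta}$ for all large $L$, the threshold depending on $\lambda$ and $M$.

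\emph{Second step: descent.} For $L\geq C_0M$, \eqref{E}, \eqref{FK} and \eqref{morrey} give
\[
 \fint_Bh_a^2\leq CM^3\big(L^{-2\beta}+A(a,L)^{1+\theta}\big).
\]
Suppose that $A(a,L)\leq L^{-\beta}$. Since $\eta=0$ on $B(x,L/2)$, Chebyshev's inequality yields
\[
 A(a+L^{-\tau},L/2)\leq C_1M^3L^{2\tau}L^{-\beta-\beta\theta}=C_1M^3L^{-2\tau}\cdot L^{-\beta}.
\]
This is at most $(L/2)^{-\beta}$ as soon as $L\geq L_0:=(C_1M^3)^{1/(2\tau)}$. We take $C_1\geq\max(1,C_0)$, so that $L_0\geq C_0M$. Start from $L=2^kL_0$ with $k$ large, and halve $k$ times. The increments of $a$ form a geometric series, so
\[
 A(a_0,L_0)\leq L_0^{-\beta}\quad\text{for some }a_0\leq C .
\]
The dependence on $\lambda$ has disappeared.

\emph{Third step: the scale $L=L_0$.} For $a\geq a_0$, set
\[
 J(a)=\fint_B|\nabla h_a|^2,\qquad \alpha(a)=\frac{|\{h_a>0\}|}{|B|}\leq L^{-\beta}.
\]
By \eqref{E}, $J(a_0)\leq C$. For $t\geq1$ we have $h_{a+t}\leq h_a^2/t$, so $\fint_Bh_{a+t}|f|\leq CJ(a)/t$ by Lemma \ref{trace}. By \eqref{FK},
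\[
 \alpha(a+t)\leq t^{-2}\fint_Bh_a^2\leq Ct^{-2}L^{2-4\tau}J(a).
\]
Insert both bounds in \eqref{E}. As $M^3L^{-4\tau}\leq1$, we find $J(a+t)\leq CJ(a)/t$. Fix $t_0$ with $J(a+t_0)\leq J(a)/2$. Then for every integer $k\geq0$,
\[
 \alpha(a_0+(k+1)t_0)\leq CL^22^{-k}.
\]

Finally, since $f$ is bounded, \eqref{E} gives $J(a)\leq CM\alpha(a)$. With \eqref{FK}, this yields \eqref{stamp} with $K=CML^2\leq CL^3$. Choose $k\leq C\log L$ such that $C_\theta K(CL^22^{-k})^\theta\leq1$. Then $h_a=0$ for $a=a_0+(k+1)t_0+1$. As $\eta(x)=0$, we conclude that $\pm\phi(x)\leq C\log L_0\leq C\log M$.

The point $x$ is arbitrary, so $M\leq C\log M$, and $M$ is bounded. \cqfd

\subsection{Higher order estimates and decay}

The Aubin-Yau inequality reads
\[
 \Delta_{\omega_\phi}\big(\log\operatorname{tr}_\omega\omega_\phi-C\phi\big)\geq\operatorname{tr}_{\omega_\phi}\omega-C',
\]
with constants independent of $\lambda$. For fixed $\lambda$ the function in parentheses is bounded, so the Omori-Yau maximum principle applies. With the $C^0$ bound, it gives $C^{-1}\omega\leq\omega_\phi\leq C\omega$. The Evans-Krylov and Schauder estimates then bound $\phi$ in $C_b^\infty$, uniformly in $\lambda$.

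Consider the operator
\[
 \mathcal{P}u=\frac{dd^cu\wedge\sum_j\omega_\phi^j\wedge\omega^{N-1-j}}{\omega^N}.
\]
It is symmetric, in divergence form and uniformly elliptic, and $\mathcal{P}\phi=e^{f+\lambda\phi}-1$. Let $U\geq0$ be the Green potential solving $\mathcal{P}U=-|e^f-1|$. The Green function bound and Fubini's theorem give
\[
 U(x)\leq C\int_0^\infty\Big(\fint_{B(x,R)}|f|\Big)R\,dR .
\]
Wherever $u=\pm\phi-U$ is positive, $\mathcal{P}u\geq c\lambda u$. Apply the maximum principle to $u-\eps\tilde d$, with $\tilde d$ a smoothed distance function, and let $\eps\to0$. We get $u\leq0$, that is, $|\phi|\leq U$.

A subsequence of the solutions of $(E_\lambda)$ converges in $C^\infty_{loc}$ as $\lambda\to0$. The limit has all the properties stated in Theorem \ref{CY}.

\subsection{Uniqueness}

The solution $\omega_\phi$ satisfies the same hypotheses as $\omega$. So it suffices to show that a bounded smooth $\omega$-psh function $u$ with $\omega_u^N=\omega^N$ is constant. Normalise $\sup u=0$, and let $M=\max(2,\sup|u|)$.

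By the arithmetic-geometric mean inequality, $-u$ is superharmonic. Its infimum is $0$. Fix $x$ and $a>0$. By the weak Harnack inequality, the fraction of $B(x,L)$ on which $-u>a$ tends to $0$ as $L\to\infty$.

The proof of Lemma \ref{energy} used no upper bound on the Hessian. It therefore applies to $u$, with $f=0$, $\lambda=0$ and the minus sign. Together with \eqref{FK}, it gives \eqref{stamp} with $K=CM^3$, independent of $L$. Hence $-u(x)\leq a+CM^{3/2}\alpha(a)^{\theta/2}$, and $\alpha(a)\to0$ as $L\to\infty$. As $a>0$ and $x$ are arbitrary, $u=0$. This ends the proof of Theorem \ref{CY}. \cqfd

\begin{small}
\begin{thebibliography}{99}
\bibitem{auv1} H. Auvray, \emph{From ALE to ALF gravitational instantons}, arXiv:1210.1654.
\bibitem{auv2} H. Auvray, \emph{From ALE to ALF gravitational instantons. II}, arXiv:1304.3342.
\bibitem{bs} G. Bellamy, T. Schedler, \emph{A new linear quotient of $\C^4$ admitting a symplectic resolution}, Math. Z. 273 (2013).
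\bibitem{bd} R. Bielawski, A. Dancer, \emph{The geometry and topology of toric hyperk\"ahler manifolds}, Comm. Anal. Geom. 8 (2000).
\bibitem{bf} R. Bielawski, L. Foscolo, \emph{Hypertoric varieties, $W$-Hilbert schemes, and Coulomb branches}, arXiv:2304.08125.
\bibitem{bm} O. Biquard, V. Minerbe, \emph{A Kummer construction for gravitational instantons}, Comm. Math. Phys. 308 (2011).
\bibitem{bk} Z. B{\l}ocki, S. Ko{\l}odziej, \emph{On regularization of plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc. 135 (2007).
\bibitem{cgt} J. Cheeger, M. Gromov, M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982).
\bibitem{cc} G. Chen, X. Chen, \emph{Gravitational instantons with faster than quadratic curvature decay (II)}, arXiv:1508.07908.
\bibitem{cy} S.-Y. Cheng, S.-T. Yau, \emph{On the existence of a complete K\"ahler metric on non-compact complex manifolds and the regularity of Fefferman's equation}, Comm. Pure Appl. Math. 33 (1980).
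\bibitem{cdr} R. Conlon, A. Degeratu, F. Rochon, \emph{Quasi-asymptotically conical Calabi-Yau manifolds}, Geom. Topol. 23 (2019).
\bibitem{csc} T. Coulhon, L. Saloff-Coste, \emph{Vari\'et\'es riemanniennes isom\'etriques \`a l'infini}, Rev. Mat. Iberoamericana 11 (1995).
\bibitem{dem} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book.
\bibitem{fef} C. Fefferman, \emph{The uncertainty principle}, Bull. Amer. Math. Soc. 9 (1983).
\bibitem{grg} G. Gibbons, P. Rychenkova, R. Goto, \emph{HyperK\"ahler quotient construction of BPS monopole moduli spaces}, Comm. Math. Phys. 186 (1997).
\bibitem{hein} H.-J. Hein, \emph{Gravitational instantons from rational elliptic surfaces}, J. Amer. Math. Soc. 25 (2012).
\bibitem{hklr} N. Hitchin, A. Karlhede, U. Lindstr\"om, M. Ro\v{c}ek, \emph{Hyperk\"ahler metrics and supersymmetry}, Comm. Math. Phys. 108 (1987).
\bibitem{ir} Y. Ito, M. Reid, \emph{The McKay correspondence for finite subgroups of $SL(3,\C)$}, in Higher-dimensional complex varieties, de Gruyter, 1996.
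\bibitem{joy} D. Joyce, \emph{Compact manifolds with special holonomy}, Oxford University Press, 2000.
\bibitem{kis} C. Kiselman, \emph{The partial Legendre transformation for plurisubharmonic functions}, Invent. Math. 49 (1978).
\bibitem{kol} S. Ko{\l}odziej, \emph{The complex Monge-Amp\`ere equation}, Acta Math. 180 (1998).
\bibitem{leb} C. LeBrun, \emph{Complete Ricci-flat K\"ahler metrics on $\C^n$ need not be flat}, Proc. Sympos. Pure Math. 52 (1991).
\bibitem{ly} P. Li, S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986).
\bibitem{liu} J. Liu, \emph{Complete Ricci-flat K\"ahler metrics with prescribed asymptotic cones}, arXiv:2612.13279.
\bibitem{min} D. Min, \emph{Construction of higher-dimensional ALF Calabi-Yau metrics}, arXiv:2306.01866.
\bibitem{mine} V. Minerbe, \emph{Rigidity for multi-Taub-NUT metrics}, J. Reine Angew. Math. 656 (2011).
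\bibitem{nt} H. Nakajima, Y. Takayama, \emph{Cherkis bow varieties and Coulomb branches of quiver gauge theories of affine type $A$}, Selecta Math. 23 (2017).
\bibitem{ozu} T. Ozuch, \emph{Energy and topology of Ricci-flat $4$-manifolds}, arXiv:2611.33132.
\bibitem{sc} L. Saloff-Coste, \emph{Aspects of Sobolev-type inequalities}, Cambridge University Press, 2002.
\bibitem{sz} S. Sun, R. Zhang, \emph{Collapsing geometry of hyperk\"ahler $4$-manifolds and applications}, arXiv:2108.12991.
\bibitem{ty} G. Tian, S.-T. Yau, \emph{Complete K\"ahler manifolds with zero Ricci curvature}, I, J. Amer. Math. Soc. 3 (1990); II, Invent. Math. 106 (1991).
\bibitem{yc} Y. Yomdin, G. Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.
\end{thebibliography}
\end{small}

\end{document}
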